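\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Bubble towers and arbitrarily fast blow up for the mass critical Schr\"odinger equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

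\begin{abstract}
For the equation $iu_t+\Delta u+|u|^2u=0$ in $\R^{2+1}$ and any $K\geq 1$, we construct finite time blow up solutions made of $K$ concentric copies of a vortex standing wave, at scales $\lambda_K(t)\ll\dots\ll\lambda_1(t)$, and of a remainder that is arbitrarily small in $H^1$. The scales can tend to zero faster than any given function. In particular there is no universal upper bound on the blow up rate of $H^1$ solutions, nor on the growth of solutions that are global forward in time.
\end{abstract}

\section{Introduction}
\subsection{Setting of the problem and statement of the result}

We study the focusing cubic Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+\Delta u+|u|^2u=0,\quad x\in\R^2,\ t\in\R.
\end{equation}
It conserves the mass $\|u\|_2^2$ and the energy $\frac12\|\nabla u\|_2^2-\frac14\|u\|_4^4$. The scaling $u\to\lambda u(\lambda^2t,\lambda x)$ preserves the equation and the mass, and so does the pseudo-conformal transformation
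\begin{equation}\label{pc}
u\to t^{-1}e^{i|x|^2/4t}\,\bar u(1/t,x/t).
\end{equation}
The Cauchy problem is locally well posed in $H^1$, and a solution can be continued as long as $\|\nabla u\|_2$ stays bounded, see \cite{Ca}. We place the blow up time at $t=0$ and work with $t>0$. The symmetry $u\to\bar u(-t)$ then gives blow up in the future.

Below the mass of the positive ground state there is no blow up \cite{W1}. At that mass the only blow up solution, up to symmetries, is the image of the standing wave under \eqref{pc}, for which $\|\nabla u\|_2\sim t^{-1}$ \cite{Me2}. The same rate occurs for the solutions of Bourgain and Wang \cite{BW}, see also \cite{MRS1}, and for the multi-point solutions of Merle \cite{Me1}. The stable log-log rate $(\ln|\ln t|/t)^{1/2}$ was obtained by Perelman \cite{P1} in dimension one and by Merle and Rapha\"el \cite{MR1,MR2}; for vortices see \cite{SZ}. Rapha\"el \cite{R} proved that, slightly above the ground state mass, every other rate is at least $t^{-1}$. For recent results that hold at any mass we refer to \cite{KK,MD}. The work closest to ours is that of Martel and Rapha\"el \cite{MaR}. They let several bubbles of equal size collide at a point and obtained the rate $|\ln t|/t$ and, by \eqref{pc}, the growth $\ln t$ in infinite time. These are the fastest rates that we know of in the literature.

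We address two questions. The first is whether the blow up rate obeys any universal upper bound. Such a bound holds for radial solutions of mass supercritical, energy subcritical equations \cite{MRS2}, and none is known for \eqref{nls}; see the discussion in \cite{MaR}, and \cite{MMR} for fast rates for the critical gKdV equation. The second question is whether bubbles can concentrate one inside another. Such towers exist in energy critical problems \cite{J,JK,KP,HK,Y}. They do not exist for the mass critical self-dual equivariant Chern--Simons--Schr\"odinger equation \cite{KKO}.

A function on $\R^2$ is $m$-equivariant if it has the form $e^{im\theta}v(r)$ in polar coordinates; we call $v$ its profile. This class is preserved by \eqref{nls}. It contains a standing wave $e^{it}Q$, the vortex \cite{Mi}:
\begin{equation}\label{Q}
\Delta Q-Q+|Q|^2Q=0,\quad Q=e^{im\theta}q(r),\quad q>0.
\end{equation}
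We take for $Q$ a multiple of a minimizer of $\|v\|_{H^1}$ among $m$-equivariant functions with $\|v\|_4=1$.

We say that $\lambda(t)=e^{-\tau(t)}$ is an \emph{admissible scale} if $\tau$ is $C^2$ for small $t>0$, $\tau\to+\infty$ as $t\to0$, and $\omega=-\tau'$ satisfies, for small $t$,
\begin{equation}\label{adm}
\omega\geq\tau,\qquad |\omega'|\leq C\omega^2/\tau.
\end{equation}
For example, $\exp(-t^{-c})$ is admissible for every $c>0$. If $\lambda$ is admissible, so is $\exp(-\lambda^{-20})$.

\begin{theorem}\label{T}
Let $K\geq1$ and let $m\geq10^{K+3}$ be even. Let $\lambda_1,\dots,\lambda_K$ be admissible scales with
\begin{equation}\label{sep}
\lambda_{n+1}\leq\exp(-\lambda_n^{-20}),\quad 1\leq n<K.
\end{equation}
For any $\varepsilon>0$ there exist $t_0>0$ and an $m$-equivariant solution $u\in C((0,t_0],H^1)$ of \eqref{nls}, with $\|xu(t)\|_2$ bounded, of the form
\begin{equation}\label{form}
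u(t,x)=\sum_{n=1}^K\frac{e^{i\gamma^{(n)}(t)}}{\ell^{(n)}(t)}\,Q\Big(\frac{x}{\ell^{(n)}(t)}\Big)+u^{\rm rad}(t,x),\qquad \|u^{\rm rad}(t)\|_{H^1}\leq\varepsilon.
\end{equation}
As $t\to0$, $\ell^{(n)}(t)/\lambda_n(t)\to1$ and $u^{\rm rad}(t)$ converges in $H^1$. In particular,
$$\lambda_K(t)\|\nabla u(t)\|_2\to\|\nabla Q\|_2.$$
\end{theorem}

\begin{corollary}\label{C}
For any continuous $\Phi:(0,1]\to\R_+$ there is an $H^1$ solution $u$ of \eqref{nls} that blows up at $t=0$ and satisfies $\|\nabla u(t)\|_2\geq\Phi(t)$ for all small $t>0$. There is also an $H^1$ solution $v$, global forward in time, with $\|\nabla v(t)\|_2\geq\Phi(1/t)$ for all large $t$. The masses of $u$ and $v$ are bounded independently of $\Phi$.
\end{corollary}

\begin{remark}
The mass of our solutions is close to $K\|Q\|_2^2$, which is far above the ground state mass. We do not claim that they lie in higher Sobolev spaces. The bound on $m$ and condition \eqref{sep} are chosen for convenience. No spectral hypothesis or numerical computation is used.
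\end{remark}

\subsection{Strategy of the proof}

We follow the scheme developed by Perelman \cite{P2} for Schr\"odinger maps, after Krieger, Schlag and Tataru \cite{KST}. The scale is prescribed first. The inner region then dictates a wave that must be present in the remote region, and this wave is put into the profile at the blow up time. The remainder is controlled by energy estimates forward from the singular time, and the solution is obtained by compactness.

Here the bubble is exponentially localized, and its scale obeys $\lambda^3\lambda''=a$, where $a$ is proportional to its deficit of mass. So we must arrange that $a\approx\sigma^2$, where $\sigma=\lambda^2\omega$. The wave that does this is a train of short pulses. A pulse of $L^2$ size $A$, focused at scale $\lambda$, changes $a$ by $A^3$ through a three wave resonance. Up to logarithms we need $A=\lambda^{4/3}$, and the $H^1$ norms $A/\lambda$ are summable.

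For very fast scales the difficulty is that the smooth part of the solution, including the larger bubbles, has to be smaller than a power of $\lambda$ in the core. Equivariance provides this, because a smooth $m$-equivariant function vanishes to order $m$ at the origin. It therefore suffices to know that, apart from the explicit pulses, the solution has slightly more than two derivatives. We recover this regularity after adding each bubble, which allows an induction on the number of bubbles.

Section 2 constructs the approximate solutions. Section 3 controls the remainder and tunes the pulses to the phases of the bubbles by Brouwer's theorem. The modulated profile is the one used in \cite{MRS1,MaR}. The energy functional is a variant of that of Rapha\"el and Szeftel \cite{RS}, and the compactness argument goes back to \cite{Me1}.

\section{Approximate solutions}
\subsection{Preliminaries}

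All solutions and remainders below are $m$-equivariant. We write $(f,g)=\re\int f\bar g$ and $\Lambda=1+y\cdot\nabla$, and we fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. With $\cN(v)=|v|^2v$ we have
$$\cN(R+v)=\cN(R)+\cV_Rv+\cB_R(v)+\cN(v),$$
$$\cV_Rv=2|R|^2v+R^2\bar v,\qquad \cB_R(v)=2R|v|^2+\bar Rv^2.$$
The operator $\cL=-\Delta+1-\cV_Q$ is symmetric for $(\cdot,\cdot)$. On the real and imaginary parts of the profile it acts as
$$L_+=-\Delta_m+1-3q^2,\quad L_-=-\Delta_m+1-q^2,\quad \Delta_m=\partial_r^2+r^{-1}\partial_r-m^2r^{-2}.$$
By standard ODE arguments, $r^{-m}q$ is smooth, even and positive, and $Q$ belongs to the class $\mathcal Y$ of smooth functions each of whose derivatives is $O(\la y\ra^Ce^{-|y|})$ for some $C$.

\begin{lemma}\label{lin}
There is $\rho\in\mathcal Y$ with real profile such that $\cL\rho=-\frac14|y|^2Q$, and $\kappa:=-(\rho,Q)>0$. Let $\cK$ be the real span of $\psi_1=iQ$, $\psi_2=\Lambda Q$, $\psi_3=i|y|^2Q$, $\psi_4=\rho$. Then $i\cL$ preserves $\cK$ and is nilpotent on it, the form $(\cdot,i\,\cdot)$ is nondegenerate on $\cK$, and for some $c>0$
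\begin{equation}\label{coer}
(\cL v,v)\geq c\|v\|_{H^1}^2-C\sum_{k=1}^4(v,i\psi_k)^2.
\end{equation}
\end{lemma}

\begin{proof}
Since $q>0$, we have $L_-\geq0$ with kernel $\R q$. By minimality $L_+$ has exactly one negative eigenvalue. We check that $\ker L_+=0$ with the Pohozaev function method of \cite{SW}. Put $D=r^{1/3}\partial_r$ and $w=r^{1/3}q$. Then
$$D^2w-Vw+w^3=0,\qquad V=r^{2/3}+(m^2-\tfrac19)r^{-4/3}.$$
The function $Z=\frac12(Dw)^2-\frac12Vw^2+\frac14w^4$ vanishes at $0$ and $\infty$, and $DZ=-\frac12w^2DV$. As $V$ first decreases and then increases, $Z>0$. Suppose that $\nu q$ is a nonzero element of $\ker L_+$. By Sturm's theorem $\nu$ changes sign exactly once. We have $D(w^2D\nu)=-2w^4\nu$, and $w^2D\nu$ vanishes at $0$ and $\infty$, so $D\nu$ has a fixed strict sign. The function $X=wDw\,D\nu+\frac12w^4\nu$ also vanishes at $0$ and $\infty$. But $DX=-2ZD\nu$, a contradiction.

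Thus $\rho$ exists, and it lies in $\mathcal Y$ by standard decay estimates. The algebraic statements follow from
$$\cL(iQ)=0,\quad \cL\Lambda Q=-2Q,\quad \cL(i|y|^2Q)=-4i\Lambda Q,$$
$$(\Lambda Q,Q)=0,\quad(\Lambda Q,|y|^2Q)=-\|yQ\|_2^2=-8\kappa.$$
The form of $L_+$ is nondegenerate of index one, and $\Lambda q$ is a null vector whose orthogonal for this form is $q^\perp$. So the form is nonnegative on $q^\perp$ and vanishes there only on $\R\Lambda q$. Therefore $(\cL v,v)>0$ for nonzero $v\perp i\cK$, and \eqref{coer} follows by compactness as in \cite{W2}.
\end{proof}

Given a scale $\lambda\in(0,1]$, we use the rescaled Sobolev and H\"older norms
$$\|g\|_{(p)}=\|g\|_2+\lambda^p\|g\|_{\dot H^p},\qquad \|g\|_Y=\|g(\lambda\,\cdot)\|_{C^{9/4}}.$$
For $1<p<9/4$ and $0\leq p'\leq p$ we have, uniformly in $\lambda$,
\begin{align}
\|\cN(g+e)-\cN(g)\|_{(p')}&\lesssim\big(\|g\|_\infty+\lambda^{-1}\|e\|_{(p)}\big)\big(\|g\|_Y+\lambda^{-1}\|e\|_{(p)}\big)\|e\|_{(p')},\label{N1}\\
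\|\cN(g+S)-\cN(g)\|_{(p)}&\lesssim(\|g\|_2+\|S\|_2)\nonumber\\
&\qquad\times\big((\|g\|_\infty+\|S\|_\infty)\|S\|_Y+\|S\|_\infty\|g\|_Y\big).\label{N2}
\end{align}
By scaling it suffices to take $\lambda=1$. The first bound holds because $C^{9/4}$ and $H^p$ act on $H^{p'}$ by multiplication, and the product estimate in $C^{9/4}$ is tame. For the second, decompose each monomial according to the factor of highest dyadic frequency $M$. That factor is $O(M^{-9/4})$ in $L^\infty$, and the other two are placed in $L^2$ and $L^\infty$.

\subsection{Inner region: a single pulse}

Near the bubble a pulse solves the linearized equation $i\zeta_s=\cL\zeta$. Long before it arrives, it is a free wave.

\begin{lemma}\label{pulse}
There exist smooth functions $\zeta=f+h$ and $\zeta^0$ of $(s,y)$, Schwartz in $y$, with the following properties for all $N$ and all space-time multi-indices $\alpha$.

\noindent(i) $i\zeta_s=\cL\zeta$, $\ i\zeta^0_s+\Delta\zeta^0-\zeta^0=0$, and
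\begin{equation}\label{heq}
h_s+\cL(ih)=iQ^2\bar\zeta,\qquad|\partial^\alpha h|\lesssim\la s\ra^{-N}e^{-|y|}.
\end{equation}
(ii) As $s\to-\infty$, every Schwartz seminorm of $\zeta(s)-\zeta^0(s)$ is $O(|s|^{-N})$.

\noindent(iii) Both $\zeta$ and $\zeta^0$ satisfy
\begin{equation}\label{disp}
\|\zeta\|_{H^1}+\la s\ra^{-1}\|y\zeta\|_2\lesssim1,\qquad|\partial^\alpha\zeta|\lesssim\min\big(\la s\ra^{-1},\la y\ra^N\la s\ra^{-N}\big).
\end{equation}
(iv) $\zeta(s)\perp i\cK$ for all $s$, and
\begin{equation}\label{cub}
\mathcal C:=\int_\R\big[(\cN(\zeta),iQ)+2(\cB_Q(\zeta),ih)\big]ds=\kappa.
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1: stationary waves.} For $E=1+k^2$ with $k$ large, we solve for profiles
\begin{equation}\label{LS}
\begin{split}
f_E&=J_m(kr)+(-\Delta_m-k^2-i0)^{-1}q^2(2f_E+g_E),\\
g_E&=(-\Delta_m+k^2+2)^{-1}q^2(f_E+2g_E).
\end{split}
\end{equation}
With respect to $r'dr'$ the two resolvents have the kernels $\frac{i\pi}2J_m(kr_<)H^{(1)}_m(kr_>)$ and $I_m(\tilde kr_<)K_m(\tilde kr_>)$, where $\tilde k^2=k^2+2$. Both are $O(k^{-1}(rr')^{-1/2})$. Hence the operators in \eqref{LS} have norm $O(k^{-1})$ on $\mathcal X=r^{-1/2}L^\infty$, and there is a unique solution, with
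\begin{equation}\label{born}
\|J_m(k\,\cdot)\|_{\mathcal X}\lesssim k^{-1/2},\qquad\|f_E-J_m(k\,\cdot)\|_{\mathcal X}+\|g_E\|_{\mathcal X}\lesssim k^{-3/2}.
\end{equation}
On $\R^2$ the resolvent kernels are $\frac i4H_0^{(1)}(k|y-y'|)$ and $\frac1{2\pi}K_0(\tilde k|y-y'|)$. Locally in $k$, their $N$-th derivatives in $k$ are $O(|y-y'|^{-1/2}\la y-y'\ra^N)$, with an extra factor $e^{-\tilde k|y-y'|}$ for the second one. So the system for $(qf_E,qg_E)\in\mathcal X^2$ depends smoothly on $E$. Using \eqref{LS} again, and elliptic regularity, we obtain locally uniformly in $E$
\begin{equation}\label{fE}
|\partial_E^N\partial_y^\alpha(e^{im\theta}f_E)|\lesssim\la y\ra^N,\qquad|\partial_E^N\partial_y^\alpha(e^{im\theta}g_E)|\lesssim e^{-|y|}.
\end{equation}

{\it Step 2: wave packets.} Let $\phi\in C_0^\infty$ be supported at large $E$. We define $f,h,\zeta^0$ by their profiles
$$\int e^{-iEs}\phi f_E\,dE,\qquad\overline{\int e^{-iEs}\phi g_E\,dE},\qquad\int e^{-iEs}\phi J_m(kr)\,dE.$$
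Then
$$(i\partial_s+\Delta-1+2|Q|^2)f=-Q^2\bar h,\qquad(i\partial_s+\Delta-1+2|Q|^2)h=-Q^2\bar f,$$
which gives the equations in (i). Integration by parts in $E$ and \eqref{fE} give the bound on $h$ and the bound $\la y\ra^N\la s\ra^{-N}$ in \eqref{disp}. In particular $F=2|Q|^2f+Q^2\bar h$ is Schwartz in $(s,y)$. The Fourier transform of $\zeta^0(0)$ is in $C_0^\infty$, and the choice of the outgoing resolvent means that
$$f(s)=\zeta^0(s)+i\int_{-\infty}^se^{i(s-s')(\Delta-1)}F(s')\,ds'.$$
The free flow grows at most polynomially in Schwartz seminorms. This proves (ii), and shows that $e^{-is(\Delta-1)}f(s)$ is bounded in the Schwartz class, which gives the rest of (iii). For $\psi\in\cK$, the function $(\zeta(s),i\psi)$ is a polynomial by nilpotency. It tends to zero, so it vanishes.

Since $\mathcal C$ is cubic in $\phi$, it remains to find $\phi$ with $\mathcal C>0$.

{\it Step 3: $I(E)=\int_0^\infty q(f_E+g_E)\,dr$ is nonzero for large $E$.} We have $E(f_E,g_E)^t=\mathcal H(f_E,g_E)^t$, where
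$$\mathcal H=\begin{pmatrix}-\Delta_m+1-2q^2&-q^2\\ q^2&\Delta_m-1+2q^2\end{pmatrix},$$
and $I(E)$ is the pairing of $(f_E,g_E)$ with $(q/r,q/r)$ for the measure $r\,dr$. The transpose of $\mathcal H$ maps $r^l$ times a smooth even vector to $r^{l-2}$ times such a vector. It multiplies the leading coefficient of the first component by $m^2-l^2$. We integrate by parts $m/2$ times, with $l=m-1,m-3,\dots,1$. There are no boundary terms, since $f_E$ and $g_E$ vanish to order $m$. We get
$$E^{m/2}I(E)=\int_0^\infty(\Psi_1f_E+\Psi_2g_E)\,dr,$$
where $\Psi_1,\Psi_2$ are smooth on $[0,\infty)$, decay exponentially with their derivatives, and $\Psi_1(0)\neq0$. Recall that $\int_0^\infty J_m=1$ and $\int_x^\infty J_m=O(x^{-1/2})$. By \eqref{born}, the right side equals $\Psi_1(0)k^{-1}+O(k^{-3/2})$.

{\it Step 4: the resonance.} Fix a large $E_0$ and a nonzero $\varphi_0\geq0$ in $C_0^\infty(\frac34E_0,\frac54E_0)$. Let $\varphi(E)=\chi(|E|/E_0)$ and
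$$\phi(E)=i\,\overline{I(E)}\,\varphi_0(E)+\varphi(E-k_0^2),\qquad k_0\to\infty.$$
Accordingly we split $f=f_{lo}+f_{hi}$ and $h=h_{lo}+h_{hi}$. Integration in $s$ retains in \eqref{cub} only the triples with $\pm E_1\pm E_2\pm E_3=0$. These consist of one low energy and two high energies of opposite signs. By \eqref{born}, the terms containing $h_{hi}$ are $O(k_0^{-2})$. The other terms give
$$\mathcal C=4\pi\int_\R\int_0^\infty q\,|f_{hi}|^2\im(f_{lo}+\bar h_{lo})\,r\,dr\,ds+O(k_0^{-2}),$$
in terms of profiles. With the same error we may replace $f_E$ by $J_m(kr)$ in $f_{hi}$. If $k,k'=k_0+O(k_0^{-1})$ and $\Psi\in L^1(dr)$, the asymptotics of $J_m$ and the Riemann--Lebesgue lemma give
$$k_0\int_0^\infty\Psi(r)J_m(kr)J_m(k'r)\,r\,dr\to\frac1\pi\int_0^\infty\Psi\,dr.$$
We apply this with $\Psi=q(f_E+g_E)$ and find
$$k_0\,\mathcal C\to8\pi\iint|I(E)|^2\varphi_0(E)\varphi(E')\varphi(E'+E)\,dE'dE>0.\qedhere$$
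\end{proof}

\subsection{Remote region: the train of pulses}

Let $\tau_n,\omega_n$ be associated with $\lambda_n$, and put $\sigma_n=\lambda_n^2\omega_n$. By \eqref{adm},
\begin{equation}\label{om}
\tau_n\leq\omega_n\lesssim\tau_n^C,\qquad\sigma_n'/\sigma_n=\omega_n(2+O(\tau_n^{-1})).
\end{equation}
For $0\leq n\leq K$ we set $\delta_n=10^{-n-1}$ and $p_n=2+2\delta_n$. Thus $p_{n-1}=2+20\delta_n<9/4$ and $m\delta_n\geq100$.

A pulse of level $n$ is indexed by $j=(n,k)$, where $k$ is a large integer. Its time $t_j$, amplitude $A_j$ and window $I_j$ are defined by
\begin{equation}\label{Aj}
\begin{split}
&\tau_n(t_j)=\sqrt k,\qquad A_j^3=\sigma_n^2(t_{(n,k)})-\sigma_n^2(t_{(n,k+1)}),\\
&I_j=(t_j^-,t_j^+),\qquad t_j^\pm=t_j\pm d_j,\qquad d_j=\lambda_n(t_j)^{2-\delta_n}.
\end{split}
\end{equation}
Consecutive times of one level are at distance about $(\omega_n\tau_n)^{-1}\gg d_j$.

We work on an interval $[t_*,t_0]$ with $t_*>0$, and keep only the finitely many pulses with $[t_j-2d_j,t_j+2d_j]\subset(t_*,t_0)$. Each of them has two free parameters,
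\begin{equation}\label{box}
\ell_j\in[\tfrac12\lambda_n(t_j),2\lambda_n(t_j)],\qquad\gamma_j\in[0,2\lambda_K(t_*)^{-2}].
\end{equation}
The time $t_0$ is always taken small enough. This smallness, and all constants, are independent of $t_*$ and of the parameters \eqref{box}. Set $s_j=(t-t_j)/\ell_j^2$, $\Gamma_j=\gamma_j+(t-t_j^-)/\ell_j^2$, and
\begin{equation*}
\begin{split}
z_j^0&=A_j\ell_j^{-1}e^{i\Gamma_j}\zeta^0(s_j,x/\ell_j),\\
z_j&=z_j^0+\chi\big((t_j-t)/d_j\big)A_j\ell_j^{-1}e^{i\Gamma_j}(\zeta-\zeta^0)(s_j,x/\ell_j),\\
F_j&=A_j\ell_j^{-3}e^{i\Gamma_j}(\cV_Q\zeta)(s_j,x/\ell_j).
\end{split}
\end{equation*}
By lemma \ref{pulse}, $(i\partial_t+\Delta)z_j^0=0$, and for every $N$
\begin{equation}\label{zj}
\|(i\partial_t+\Delta)z_j+1_{I_j}F_j\|_{H^3}\lesssim\ell_j^N\,1_{t\geq t_j-2d_j}.
\end{equation}
When only the first $n$ bubbles are present, only the pulses of level at most $n$ are scattered. We therefore define, for $0\leq n\leq K$,
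$$W_n=\sum_{{\rm level}\,\leq n}z_j+\sum_{{\rm level}\,>n}z_j^0.$$
Sums over pulses are estimated by means of
\begin{equation}\label{sum}
A_j\lesssim\ell_j^{4/3}|\ln\ell_j|^C,\qquad\sum_{\ell_j\leq\varrho}\ell_j^c|\ln\ell_j|^C\lesssim\varrho^c\la\ln\varrho\ra^{C+1}\quad(c>0).
\end{equation}
In particular, by \eqref{disp},
\begin{equation}\label{W1}
\|W_n\|_{H^1}+\|xW_n\|_2+\|W_n\|_\infty\lesssim\sum_jA_j/\ell_j\to0\quad\text{as }t_0\to0.
\end{equation}
At any scale $\lambda\leq1$ we also have $\|W_n\|_Y\lesssim1+\Theta_\lambda(t)$, where
\begin{equation}\label{Th}
\Theta_\lambda(t)=\sum_{\ell_j\leq4\lambda}\Big(\frac\lambda{\ell_j}\Big)^{9/4}\frac{A_j}{\ell_j\la s_j\ra},\qquad\int_0^1\Theta_\lambda\,dt\lesssim\lambda^{7/3}\la\ln\lambda\ra^C.
\end{equation}
Indeed, the $j$-th term has integral $O(\lambda^{9/4}\ell_j^{1/12}|\ln\ell_j|^C)$. The same computation shows that $\Theta_1$ is bounded by a fixed integrable function $\Theta$. From \eqref{N1}, \eqref{N2} with $\lambda=1$ we get
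\begin{equation}\label{N3}
\|\cN(W_n+U)\|_{H^p}\lesssim(1+\|U\|_{H^p})^3(1+\Theta(t)),\quad1<p<9/4.
\end{equation}

Let $u_0=W_0+U_0$ be the solution of \eqref{nls} with $U_0(t_*)=0$. By \eqref{N3} and a continuity argument, it exists on $[t_*,t_0]$, and
\begin{equation}\label{U0}
\|U_0(t)\|_{H^{p_0}}\leq C\int_0^t(1+\Theta)\,dt'\leq1.
\end{equation}
This starts the induction.

From here to the end of subsection 3.1 we fix $n\in\{1,\dots,K\}$ and drop the index $n$ from $\lambda,\tau,\omega,\sigma,\delta,p$. The norms $\|\cdot\|_{(p)}$ and $\|\cdot\|_Y$ refer to the scale $\lambda(t)$. We write $X\lessapprox X'$ for $X\leq C\tau^CX'$, and put
$$J=J(t)=\{t'\in[t_*,t]:\ \tau(t')\leq\tau(t)+1\}.$$
On $J$ each of $\lambda,\tau,\omega,\sigma$ varies by a bounded factor. Moreover $|J|\lesssim\omega^{-1}$, and $J$ meets $O(\tau)$ windows of level $n$. The interval $[t_*,t]$ is a union of consecutive intervals of this type, along which $\lambda$ decreases geometrically.

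Our induction hypothesis is that $u_{n-1}=W_{n-1}+U$ is a Schwartz class solution of \eqref{nls} on $[t_*,t_0]$ with
\begin{equation}\label{IH}
\|U(t)\|_{H^{p_{n-1}}}\leq\tau^{1/4}.
\end{equation}
With $\Pi=\chi(\lambda^{1-\delta}|\nabla|)$, the approximate solution outside the $n$-th bubble is
$$z=W_n+\Pi U.$$
We also set $z^\flat=z-\sum1_{I_j}z_j$ and $F=\sum1_{I_j}F_j$, with sums over the pulses of level $n$, and $\varpi=\exp(-\la x/\lambda\ra/8)$.

\begin{proposition}\label{app}
Assume \eqref{IH}. Then on $[t_*,t_0]$ the following holds.

\noindent(i) $\|(1-\Pi)U\|_{(p)}\leq\lambda^{2+6\delta}$, $\ \|z\|_\infty\lesssim\tau^{1/4}$, and $\int_J(1+\|z\|_Y)\,dt\lesssim\tau^{-3/4}$.

\noindent(ii) $\|\varpi z^\flat\|_\infty+\int_J\|\varpi z^\flat\|_Y\,dt\lesssim\lambda^{10}$.

\noindent(iii) The error $\mathcal E=(i\partial_t+\Delta)z+\cN(z)+F$ satisfies $\int_J\|\mathcal E\|_{(p)}\,dt\lesssim\lambda^{2+6\delta}$.
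\end{proposition}

\subsection{Proof of proposition \ref{app}}

(i) If $\hat g$ is supported in $|\xi|\geq\lambda^{\delta-1}$, then
\begin{equation}\label{hi}
\|g\|_{(p)}\lesssim\lambda^{(1-\delta)(2+20\delta)}\|g\|_{H^{p_{n-1}}}\leq\lambda^{2+17\delta}\|g\|_{H^{p_{n-1}}}.
\end{equation}
This gives the first bound. The other two follow from $\|\Pi U\|_Y\lesssim\|U\|_\infty\lesssim\tau^{1/4}$, from \eqref{W1}, \eqref{Th}, and from $|J|\lesssim\tau^{-1}$.

(ii) Let $y=x/\lambda$. We divide the terms of $z^\flat$ into three groups.

The first group consists of $\Pi U$ and the pulses with $\ell_j\geq\lambda^{1-\delta}$. Its sum $g$ satisfies $\|\nabla^mg\|_\infty\lesssim\tau^{1/4}\lambda^{-m(1-\delta)}$. Since $g$ is smooth and $m$-equivariant, its derivatives of order less than $m$ vanish at the origin. By Taylor's formula,
$$\lambda^l|\nabla^lg|\lesssim\tau^{1/4}\lambda^{m\delta}|y|^{m-l},\quad l\leq3,$$
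which suffices because $m\delta\geq100$.

The second group consists of the pulses with $\ell_j\leq\lambda^{200}$. For each of them, the $L^\infty$ norm and the time integral of the $Y$ norm are $O(\ell_j^{1/12}|\ln\ell_j|^C)$. By \eqref{sum} their total is $O(\lambda^{16})$.

There remain $O(\tau^2)$ pulses with $\lambda^{200}<\ell_j<\lambda^{1-\delta}$. Let $j$ be one of them, of level $n'$. If $|\tau_{n'}(t)-\tau_{n'}(t_j)|\leq1$, then $\tau_{n'}(t)$ is comparable to $\tau(t)$, so $n'=n$ by \eqref{sep}. In this case $\ell_j\sim\lambda$, and the pulse occurs in $z^\flat$ only if $t\notin I_j$, so that $|s_j|\gtrsim\lambda^{-\delta}$. If $|\tau_{n'}(t)-\tau_{n'}(t_j)|>1$, then $|t-t_j|\gtrsim\omega_{n'}(t_j)^{-1}\gtrsim\tau^{-C}$, so that $|s_j|\gtrsim\tau^{-C}\ell_j^{-2}$. In both cases
$$\la x/\ell_j\ra\la s_j\ra^{-1}\lesssim\lambda^\delta\la y\ra,$$
and \eqref{disp} with large $N$ completes the proof of (ii).

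(iii) Put $S=W_n-W_{n-1}$, $U'=(1-\Pi)U$ and $g=W_{n-1}+\Pi U$. Then $z=g+S$ and $u_{n-1}=g+U'$, so
$$\mathcal E=\big[(i\partial_t+\Delta)S+F\big]+\big[\cN(g+S)-\cN(g)\big]-\big[\cN(g+U')-\cN(g)\big]-(i\partial_t+\Delta)U'.$$
Only the pulses of level $n$ with $t>t_j-2d_j$ contribute to $S$, and they have $\ell_j\leq4\lambda$. So the first bracket is $O(\lambda^{10})$ by \eqref{zj}, and $\|S\|_Y\lesssim\Theta_\lambda$. By \eqref{N2}, the second bracket has norm $O(\tau^{1/2}\Theta_\lambda)$, whose integral over $J$ is $\lessapprox\lambda^{7/3}$. The third is handled by \eqref{N1} and \eqref{hi}, since $g$ satisfies the bounds given for $z$ in (i). Finally,
$$(i\partial_t+\Delta)U'=-i\Pi_tU-(1-\Pi)\big[\cN(u_{n-1})+(i\partial_t+\Delta)W_{n-1}\big].$$
The symbol of $\Pi_t$ is $O(\omega)$. The function $(i\partial_t+\Delta)W_{n-1}$ vanishes if $n=1$. Otherwise its $H^3$ norm is at most $C\lambda_{n-1}^{-4}\leq\tau^{1/4}$, by \eqref{zj}, \eqref{sum} and \eqref{sep}. So \eqref{N3} and \eqref{hi} show that the last term contributes $\lessapprox\lambda^{2+17\delta}$. \qed

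\section{Proof of the theorem}
\subsection{Main proposition}

We now add the $n$-th bubble. For real functions $\ell>0,\gamma,b,a$ of time, put
$$y=x/\ell,\quad ds=\ell^{-2}dt,\quad Tv=\ell^{-1}e^{i\gamma+ib|y|^2/4}v(y),\quad P_a=Q+a\rho,\quad R=TP_a.$$
We decompose a solution $u$ of \eqref{nls} as
\begin{equation}\label{dec}
u=R+z+e,\qquad\xi:=T^{-1}(z+e)\perp i\cK.
\end{equation}
Let $u=u_n$ be the solution whose data at $t_*$ are given by \eqref{dec} with
$$(\ell,\gamma,b,a)=(\lambda,0,\sigma,\sigma^2),\qquad T^{-1}e\in\cK.$$
By lemma \ref{lin} this determines $e(t_*)$, and $\|e(t_*)\|_{(p)}\lesssim\lambda^{10}$ by proposition \ref{app} (ii). The solution is in the Schwartz class while it exists, which justifies the computations below.

Let $\|v\|_\loc=\|e^{-|y|/4}v\|_\infty$. As long as $\|\xi\|_\loc+|a|$ is small, the orthogonality in \eqref{dec} is equivalent to an ordinary differential equation for $(\ell,\gamma,b,a)$, see 3.1.1. This defines the parameters as $C^1$ functions that depend continuously on $u\in C_tH^1$. We call a pulse $j$ of level $n$ \emph{matched} if
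\begin{equation}\label{match}
\ell(t_j^-)=\ell_j,\qquad\gamma(t_j^-)=\gamma_j.
\end{equation}

\begin{proposition}\label{mp}
Assume \eqref{IH}. The solution $u$ and the decomposition \eqref{dec} exist up to and including the time $t_j^-$ of the first unmatched pulse of level $n$, or up to $t_0$ if there is none. On that interval
\begin{align}
&|\ell/\lambda-1|+|b/\sigma-1|\leq\tau^{-1/2},\label{B1}\\
&\|e\|_{(1)}\leq\lambda^{2+4\delta},\qquad\|e\|_{(p)}\leq\lambda^{2+3\delta},\label{B2}\\
&|a|\leq\lambda^{5/2},\qquad\text{and}\quad|a-\sigma^2|\leq\sigma^2\tau^{-3/4}\ \text{ for }t\notin\textstyle\bigcup_j\bar I_j,\label{B3}
\end{align}
the union being over the pulses of level $n$.
\end{proposition}

We argue by continuity. We assume \eqref{B1}--\eqref{B3} on an interval $[t_*,\bar t]$ such that all pulses with $t_j^-<\bar t$ are matched, and we improve these bounds. In this subsection all pulses and windows are of level $n$.

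\subsubsection{Modulation equations}

For a real function $\phi(y)$ let $T_\phi v=\ell^{-1}e^{i\gamma+ib\phi}v(y)$. A direct computation gives
\begin{equation}\label{frame}
\begin{split}
\ell^2T_\phi^{-1}(i\partial_t+\Delta)T_\phi v={}&iv_s+\Delta v-\gamma_sv-i\tfrac{\ell_s}\ell\Lambda v+ib(2\nabla\phi\cdot\nabla+\Delta\phi)v\\
&-\big(b_s\phi-b\tfrac{\ell_s}\ell\,y\cdot\nabla\phi+b^2|\nabla\phi|^2\big)v.
\end{split}
\end{equation}
Set
$$\mu_1=\gamma_s-1,\quad\mu_2=\tfrac{\ell_s}\ell-b,\quad\mu_3=b_s-2b\tfrac{\ell_s}\ell+b^2-a,\quad\cM=\mu_1+i\mu_2\Lambda+\tfrac14\mu_3|y|^2.$$
In terms of $c=b/\ell$ these definitions read
\begin{equation}\label{ode}
\ell'=c+\mu_2/\ell,\qquad c'=\ell^{-3}(a+\mu_3+b\mu_2),\qquad\gamma'=\ell^{-2}(1+\mu_1).
\end{equation}
By the choice of $\rho$, the function $\Psi=(\Delta-1-\frac a4|y|^2)P_a+\cN(P_a)$ is $O(a^2)$ in $\mathcal Y$. Taking $\phi=|y|^2/4$ in \eqref{frame}, we obtain
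\begin{equation}\label{xi}
\begin{split}
i\xi_s-\cL\xi={}&\cM P_a-ia_s\rho+(\cM+\tfrac a4|y|^2)\xi-\Psi\\
&-(\cV_{P_a}-\cV_Q)\xi-\cB_{P_a}(\xi)-\cN(\xi).
\end{split}
\end{equation}
We pair this with $\psi_1,\dots,\psi_4$. The left side contributes zero. The function $\cM Q-ia_s\rho$ lies in $i\cK$, so by lemma \ref{lin} its four pairings determine $(\mu,a_s)$. This is the differential equation for the parameters, and it gives
\begin{equation}\label{mod}
|\mu|+|a_s|\lesssim\|\xi\|_\loc^2+a^2.
\end{equation}
The pairing with $iQ$ gives more precisely
\begin{equation}\label{as}
\kappa a_s=\im\int\bar Q^2\xi^2+O\big((|a|+|\mu|)(|a|+\|\xi\|_\loc)+\|\xi\|_\loc^3\big).
\end{equation}
By Sobolev's inequality $\|T^{-1}e\|_\infty\lesssim\|e\|_{(p)}$. Together with proposition \ref{app} (ii), this yields $\|\xi\|_\loc\lesssim\lambda^{2+3\delta}+\sum A_j1_{I_j}$. Hence
\begin{equation}\label{mod2}
|\mu|+|a_s|\lesssim\lambda^{4+6\delta}+\sum A_j^21_{I_j},\qquad\int_J(|\mu|+|a_s|+a^2)\,ds\lesssim\lambda^{2+6\delta}.
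\end{equation}
Here we used that $A_j\lessapprox\lambda^{4/3}$, and that in the variable $s$ the lengths of $J$ and $I_j$ are $O(\sigma^{-1})$ and $O(\lambda^{-\delta})$. In the same way \eqref{B3} gives
\begin{equation}\label{mod3}
\int_J(|a-\sigma^2|+|\mu|)\,ds\lesssim\sigma\tau^{-3/4}.
\end{equation}

In a window we have $|\ell_s/\ell|+|\mu_1|\lesssim\sigma$. So \eqref{match} implies first $|\ell/\ell_j-1|\lessapprox\lambda^{2-\delta}$, and then $|\gamma-\Gamma_j|\lessapprox\lambda^{2-2\delta}$. Since
$$T^{-1}z_j=A_j\frac\ell{\ell_j}e^{i(\Gamma_j-\gamma)-ib|y|^2/4}\zeta(s_j,\ell y/\ell_j)\quad\text{on }\bar I_j,$$
it follows that
\begin{equation}\label{win}
|\partial_y^\alpha(T^{-1}z_j-A_j\zeta(s_j))|\lesssim\lambda^3\la y\ra^{2+|\alpha|}\quad\text{on }\bar I_j.
\end{equation}
Likewise $\ell^2T^{-1}F_j-A_j\cV_Q\zeta(s_j)$ is $O(\lambda^3)$ in the Schwartz class. Both $\xi$ and $\zeta$ are orthogonal to $i\cK$, so at all times
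\begin{equation}\label{orth}
|(T^{-1}e,i\psi_k)|\lesssim\lambda^3,\quad1\leq k\leq4.
\end{equation}

\subsubsection{The equation for the remainder}

The remainder solves
\begin{equation}\label{eeq}
(i\partial_t+\Delta)e+\cV_Re=G,\qquad G=G_0-\big(\cN(z+e)-\cN(z)\big),
\end{equation}
where
$$G_0=\ell^{-2}T(\cM P_a-ia_s\rho-\Psi)-\mathcal E-(\cV_Rz-F)-\cB_R(z+e).$$
We claim that $\int_J\|G_0\|_{(p)}\,dt\lesssim\lambda^{2+6\delta}$. The first two terms are covered by \eqref{mod2} and proposition \ref{app} (iii). In the last two we write $z=z^\flat+\sum1_{I_j}z_j$. The functions $\varpi^{-2}R$ and $\lambda\varpi^{-2}R$ are bounded in $\|\cdot\|_{(p)}$ and in $Y$ respectively. So the terms containing $z^\flat$ have norm $O(\lambda^{-1}\|\varpi z^\flat\|_Y)$ and contribute $O(\lambda^9)$. By \eqref{win}, $\ell^2\|\cV_Rz_j-F_j\|_{(p)}\lesssim\lambda^3$ on $I_j$. Finally, since $H^p$ is an algebra,
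$$\ell^2\big\|\cB_R\big(\textstyle\sum1_{I_j}z_j+e\big)\big\|_{(p)}\lesssim\lambda^{4+6\delta}+\sum A_j^21_{I_j}.$$
Integration in $s$ proves the claim.

By \eqref{N1} and proposition \ref{app} (i), for $p'=1$ and $p'=p$,
$$\int_J\|\cN(z+e)-\cN(z)\|_{(p')}\,dt\lesssim\tau^{-1/2}\sup_J\|e\|_{(p')}.$$
Therefore
\begin{equation}\label{G}
\int_J\|G\|_{(1)}\,dt\lesssim\tau^{-1/2}\lambda^{2+4\delta},\qquad\int_J\|G\|_{(p)}\,dt\lesssim\tau^{-1/2}\lambda^{2+3\delta}.
\end{equation}

\subsubsection{Energy control}

Let $\eta>0$ be a small constant and $\chi_1=\chi(\eta\ln\la y\ra)$. Then $\chi_1=1$ for $\la y\ra\leq e^{1/\eta}$, and $|\nabla^l\chi_1|\lesssim\eta\la y\ra^{-l}$ for $l\geq1$. Define the bounded radial function $\phi$ by $2\nabla\phi=\chi_1^2y$, $\phi(0)=0$, and put
$$v=T_\phi^{-1}e,\qquad H=(\cL v,v).$$
For $t_0$ small depending on $\eta$, we have $\|v\|_{H^1}\sim\|e\|_{(1)}$, and $v$ also satisfies \eqref{orth}. Hence
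\begin{equation}\label{Hc}
\|v\|_{H^1}^2\lesssim H+C\lambda^6.
\end{equation}
Let $X=(1-\chi_1^2)y$ and $\Lambda_1=X\cdot\nabla+\frac12\operatorname{div}X$. By \eqref{frame} and \eqref{eeq},
$$v_s=-i\cL v+b\Lambda_1v+\mu_2\Lambda v+\mathcal G,$$
$$\|\mathcal G\|_{H^1}\leq\big(C\eta\sigma+C_\eta(\sigma^2+|a|+|\mu|)\big)\|v\|_{H^1}+C\ell^2\|G\|_{(1)}.$$
The term $C\eta\sigma$ accounts for $Q^2(e^{2ib(|y|^2/4-\phi)}-1)\bar v$, which is supported where $\chi_1\neq1$.

We have $\nabla X=(1-\chi_1^2){\rm Id}+O(\eta)$ and $\nabla\operatorname{div}X=O(\eta)$. Integration by parts gives $|(\cL v,\Lambda v)|\lesssim\|v\|_{H^1}^2$ and
$$(\cL v,\Lambda_1v)=\int(1-\chi_1^2)|\nabla v|^2+O(\eta\|v\|_{H^1}^2).$$
Applying \eqref{coer} to $\chi_1v$, we also get
$$H-\int(1-\chi_1^2)|\nabla v|^2\geq(\cL\chi_1v,\chi_1v)-C\eta\|v\|_{H^1}^2\geq-C\eta\|v\|_{H^1}^2-C\lambda^6.$$
Recall that $b>0$ and $b=(1+o(1))\ell^2\omega$. We fix $\eta$ small and use \eqref{Hc} to conclude that
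$$H_s\leq3\ell^2\omega(H+C\lambda^6)+C(\sigma^2+|a|+|\mu|)\lambda^{4+8\delta}+C\ell^2\|G\|_{(1)}\lambda^{2+4\delta}.$$
Since $\lambda_s/\lambda=\ell^2\omega$, it follows from \eqref{mod3} and \eqref{G} that the increase of $\lambda^{-3}H$ over $J$ is at most $C\tau^{-1/2}\lambda^{1+8\delta}$. We sum over the intervals that cover $[t_*,t]$ and obtain
\begin{equation}\label{I1}
\|e\|_{(1)}\lesssim\tau^{-1/4}\lambda^{2+4\delta}.
\end{equation}

\subsubsection{Control of the higher regularity}

We use the local smoothing estimates of \cite{KPV} in the following form. Let $M\geq1$, $P=1-\chi(|\nabla|/M)$, and let $(i\partial_s+\Delta)v=G_1+PG_2$ on an interval $[0,S]$. Then, uniformly in $S$ and $M$,
\begin{equation}\label{kato}
M^{1/2}\|\la y\ra^{-2}Pv\|_{L^2L^2}\lesssim\|v(0)\|_2+\|G_1\|_{L^1L^2}+M^{-1/2}\|\la y\ra^2G_2\|_{L^2L^2},
\end{equation}
and the Duhamel integral of $PG_2$ is bounded in $L^\infty L^2$ by a multiple of the last term.

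Let $Vv=V_1v+V_2\bar v$, where $V_1(s),V_2(s)$ are bounded in the Schwartz class. For every $l\geq0$ we have $\|\la y\ra^2\la\nabla\ra^lVv\|_2\lesssim\|\la y\ra^{-2}\la\nabla\ra^lv\|_2$. Suppose that $(i\partial_s+\Delta)v+PVPv=G_1$, and apply \eqref{kato} to $\la\nabla\ra^lv$. For $M$ large depending on $l$ the potential term is absorbed, and we find
\begin{equation}\label{kato2}
\|v(s)-e^{is\Delta}v(0)\|_{H^l}\lesssim M^{-1}\|v(0)\|_{H^l}+\|G_1\|_{L^1H^l}.
\end{equation}

Now fix $t$, and rescale \eqref{eeq} on $J(t)=[t',t]$ by the constant $\lambda=\lambda(t)$. We obtain an equation $(i\partial_s+\Delta)v+Vv=\tilde G$ on $[0,S]$, with $S\lesssim\lambda^{-2}$ and $V$ as above. Take $M=\tau$ and write $v=v_1+v_2$, where
\begin{align*}
(i\partial_s+\Delta+PVP)v_1&=\tilde G,&v_1(0)&=v(0),\\
(i\partial_s+\Delta+PVP)v_2&=(PVP-V)v,&v_2(0)&=0.
\end{align*}
By \eqref{kato2}, \eqref{B2} and \eqref{G},
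$$\|v_1(S)\|_{\dot H^p}\leq\|v(0)\|_{\dot H^p}+C\tau^{-1/2}\lambda^{2+3\delta},\qquad\|v_2\|_2\leq\|v\|_2+\|v_1\|_2\lesssim\lambda^{2+4\delta}.$$
The operator $V-PVP=(1-P)V+PV(1-P)$ maps $L^2$ to $H^l$ with norm $O(M^l)$. So \eqref{kato2} gives $\|v_2\|_{H^l}\lesssim\tau^lS\lambda^{2+4\delta}\lesssim1$. For a large fixed $l$, interpolation yields $\|v_2\|_{H^p}\lesssim\lambda^{2+7\delta/2}$. Recall that $p=2+2\delta$. In the original variables we have proved that
$$\|e(t)\|_{\dot H^p}\leq\|e(t')\|_{\dot H^p}+C\tau^{-1/2}\lambda^\delta.$$
Summation gives
\begin{equation}\label{I2}
\|e\|_{(p)}\lesssim\tau^{-1/2}\lambda^{2+3\delta}.
\end{equation}

\subsubsection{Control of the mass}

We first consider the times between windows. By \eqref{eeq},
$$\frac12\frac d{dt}\|e\|_2^2=\im\int\bar R^2e^2+\im\int\bar eG.$$
We compare this with \eqref{as}. Here $|a|\lesssim\sigma^2$ and $\|\xi-T^{-1}e\|_\loc\lesssim\lambda^{10}$, so the quadratic terms cancel:
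\begin{equation}\label{gap}
\Big|\frac d{ds}\big(\kappa a-\tfrac12\|e\|_2^2\big)\Big|\lessapprox\lambda^{6+3\delta}+\lambda^{2+4\delta}\ell^2\|G\|_2.
\end{equation}
The integral of the right side over $J$ is $\lessapprox\lambda^{4+3\delta}$.

Next we prove that for every window contained in $[t_*,\bar t]$,
\begin{equation}\label{kick}
a(t_j^+)-a(t_j^-)=A_j^3+O(\lambda^{4+5\delta}).
\end{equation}
On $\bar I_j$ we use a frame $\hat T$ without modulation, whose parameters are
$$\hat\ell=\ell_j+c(t_j^-)(t-t_j^-),\qquad\hat b=c(t_j^-)\hat\ell,\qquad\hat\gamma=\gamma_j+\int_{t_j^-}^t\hat\ell^{-2}dt',$$
and the time $\hat s=\int_{t_j}^t\hat\ell^{-2}dt'$. These parameters solve \eqref{ode} with $a=0$ and $\mu=0$. Since $|a|+|\mu|\lesssim\lambda^{5/2}$, three integrations over an interval of length $O(\lambda^{-\delta})$ give
\begin{equation}\label{hat}
|\ell/\hat\ell-1|+|b-\hat b|+|\gamma-\hat\gamma|\lesssim\lambda^{5/2-3\delta}\leq\lambda^{12/5}.
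\end{equation}
Also $|\hat s-s_j|\lessapprox\lambda^{2-2\delta}$. By \eqref{frame}, $w=\hat T^{-1}u-Q$ solves exactly
$$iw_{\hat s}=\cL w-\cB_Q(w)-\cN(w).$$
Write $w=A_j\zeta(\hat s)+\tilde w$. The proof of \eqref{win} applies to $\hat T$ as well. Together with \eqref{hat}, \eqref{B2} and proposition \ref{app} (ii), it gives $\|\tilde w\|_\loc\lesssim\lambda^{2+3\delta}$. From $\cL(iQ)=0$ and \eqref{heq} we get
\begin{align*}
\partial_{\hat s}(w,Q)&=-\im\int\bar Q^2w^2-(\cN(w),iQ),\\
\partial_{\hat s}(\zeta,h)&=\im\int\bar Q^2\zeta^2,\\
\partial_{\hat s}(\tilde w,h)&=\im\int\bar Q^2\zeta\tilde w-(\cB_Q(w)+\cN(w),ih).
\end{align*}
Consequently
\begin{equation*}
\begin{split}
\partial_{\hat s}\big[(w,Q)&+A_j^2(\zeta,h)+2A_j(\tilde w,h)\big]\\
&=-\im\int\bar Q^2\tilde w^2-(\cN(w),iQ)-2A_j(\cB_Q(w)+\cN(w),ih)\\
&=-A_j^3\big[(\cN(\zeta),iQ)+2(\cB_Q(\zeta),ih)\big]+O(\lambda^{4+6\delta}).
\end{split}
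\end{equation*}
At both ends of the window $|\hat s|\sim\lambda^{-\delta}$. So the boundary terms containing $h$ and the tails of the integral \eqref{cub} are $O(\lambda^{10})$. Thus $(w,Q)$ changes across $I_j$ by $-\kappa A_j^3+O(\lambda^{4+5\delta})$.

It remains to identify $(w,Q)$ at $t_j^\pm$, where $\|\xi\|_\loc\lesssim\lambda^{2+3\delta}$. Let $Q_1=T^{-1}\hat TQ-Q$. By \eqref{hat}, $|Q_1|\lesssim\lambda^{12/5}e^{-|y|/2}$. Since $T$ and $\hat T$ are unitary, $(Q,Q_1)=-\frac12\|Q_1\|_2^2$. Using $(\xi,Q)=0$, we get
$$(w,Q)=(Q+a\rho+\xi,Q+Q_1)-\|Q\|_2^2=-\kappa a+O(\lambda^{22/5}).$$
This proves \eqref{kick}.

We add up \eqref{gap} and \eqref{kick}. Each $J$ meets $O(\tau)$ windows, and $\|e\|_2^2\leq\lambda^{4+8\delta}$ at their ends. For $t$ outside the open windows we obtain
$$a(t)=\sigma^2(t_*)+\sum_{t_j<t}A_j^3+O(\lambda^{4+2\delta}).$$
By \eqref{Aj} the sum telescopes. The values $\tau(t_j)$ are spaced by $O(\tau^{-1})$, so \eqref{om} gives
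\begin{equation}\label{I3}
|a-\sigma^2|\lesssim\sigma^2\tau^{-1},\quad t\notin\textstyle\bigcup_jI_j.
\end{equation}
Inside a window, \eqref{I3} and \eqref{mod2} give
\begin{equation}\label{I4}
|a|\lessapprox\lambda^{8/3-\delta}.
\end{equation}

\subsubsection{Proof of proposition \ref{mp}}

It remains to control the scale. Write $\ell=\lambda(1+x_1)$ and $c=\lambda\omega(1+x_2)$. By \eqref{ode}, \eqref{adm} and \eqref{B1},
$$\frac1\omega\frac d{dt}\begin{pmatrix}x_1\\x_2\end{pmatrix}=\begin{pmatrix}-1&1\\-3&-1\end{pmatrix}\begin{pmatrix}x_1\\x_2\end{pmatrix}+O\Big(\frac1\tau+\frac{|a-\sigma^2|+|\mu|}{\sigma^2}\Big),$$
with zero data at $t_*$. The matrix has eigenvalues $-1\pm i\sqrt3$. Since $\omega\,dt\sim\sigma\,ds$, \eqref{mod3} shows that the error has integral $O(\tau^{-3/4})$ over $J$ with respect to $\omega\,dt$. Duhamel's formula gives
\begin{equation}\label{I5}
|\ell/\lambda-1|+|b/\sigma-1|\lesssim\tau^{-3/4}.
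\end{equation}

For small $t_0$, the estimates \eqref{I1}, \eqref{I2}, \eqref{I3}, \eqref{I4} and \eqref{I5} strictly improve \eqref{B1}--\eqref{B3}. Note that \eqref{I3} holds at the exit time of each window, so the second bound in \eqref{B3} persists beyond it. The same bounds keep $\|u\|_{H^1}$ bounded and $\|\xi\|_\loc+|a|$ small. Hence the solution and its decomposition continue until the first unmatched pulse, or until $t_0$. \qed

\medskip
If all pulses of level $n$ are matched, then $u_n=W_n+U_n$ on $[t_*,t_0]$, with
\begin{equation}\label{Un}
U_n=R+\Pi U_{n-1}+e,\qquad\|U_n\|_{H^{p_n}}\lesssim\lambda_n^{-3}.
\end{equation}
For $n<K$, \eqref{sep} gives $\tau_{n+1}^{1/4}\geq\lambda_n^{-5}$. So \eqref{IH} holds at level $n+1$, whatever the parameters of the pulses of level greater than $n$.

\subsection{Proof of the theorem}

{\it Matching the pulses.} Fix $t_*$. The parameters \eqref{box} of all pulses range over a compact box $\Omega$ of finite dimension. Order the pulses by level, and within each level by increasing time. Let $\Omega_j\subset\Omega$ be the set where all pulses preceding $j$ are matched; for the first pulse it is $\Omega$.

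By \eqref{U0}, \eqref{Un} and proposition \ref{mp}, the map
$$\Xi_j=(\ell(t_j^-),\gamma(t_j^-)),$$
computed at the level of $j$, is defined on $\Omega_j$. By \eqref{B1} and \eqref{ode} it takes values in the rectangle \eqref{box}. It is continuous, because the data of $u_n$ depend continuously on the parameters and the $H^1$ flow is continuous. By induction every $\Omega_j$ is closed.

By Tietze's theorem, $\Xi_j$ extends to a continuous map from $\Omega$ to the same rectangle. By Brouwer's theorem, the resulting map $(\Xi_j)_j:\Omega\to\Omega$ has a fixed point. If this point lies in $\Omega_j$, then pulse $j$ is matched there, and so the point lies in the next set as well. Hence all pulses are matched.

{\it Uniform bounds.} For these parameters $u=u_K$ exists on $[t_*,t_0]$. Let $\ell^{(n)},\gamma^{(n)}$ be the modulation parameters of level $n$, and let $Q^{(n)}$ denote the $n$-th term of the sum in \eqref{form}. By \eqref{Un}, \eqref{B1}--\eqref{B3} and proposition \ref{app} (i),
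$$\|U_n-U_{n-1}-Q^{(n)}\|_{H^1}\lesssim\sigma_n/\lambda_n\lesssim\lambda_n^{1/2}.$$
Together with \eqref{U0}, this gives
\begin{equation}\label{fin}
\Big\|u(t)-\sum_{n=1}^KQ^{(n)}(t)-W_K(t)\Big\|_{H^1}\lesssim\lambda_1(t)^{1/2}+\int_0^t(1+\Theta)\,dt'.
\end{equation}
In particular $\|\nabla u\|_{L^2(|x|>1)}\lesssim1$. By \eqref{W1} and the explicit form of the data, $\|xu(t_*)\|_2\lesssim1$. Since
$$\frac d{dt}\|(|x|-1)_+u\|_2\leq2\|\nabla u\|_{L^2(|x|>1)},$$
we have $\|xu(t)\|_2\lesssim1$ on $[t_*,t_0]$.

{\it Passage to the limit.} Let $t_*\to0$ along a sequence. On every compact subinterval of $(0,t_0]$, the solutions are bounded in $H^1\cap\la x\ra^{-1}L^2$, their time derivatives are bounded in $H^{-1}$, and the functions $\ell^{(n)}$, $e^{i\gamma^{(n)}}$ are uniformly Lipschitz. After extracting a subsequence, these functions converge locally uniformly, the solutions converge in $C_{\rm loc}((0,t_0],L^2)$, and $(\ell_j,e^{i\gamma_j})$ converges for every $j$.

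The limit $u$ is a solution of \eqref{nls} that is locally bounded in $H^1$. By uniqueness in this class \cite{Ca}, $u\in C((0,t_0],H^1)$. Since $\sum A_j/\ell_j<\infty$, the trains $W_K$ converge in $C([0,t_0],H^1)$ to a function $W$. The bounds \eqref{B1} and \eqref{fin}, with $W$ in place of $W_K$, and the bound on $\|xu\|_2$ pass to the limit. Thus $u^{\rm rad}(t)\to W(0)$ in $H^1$ as $t\to0$. By \eqref{W1} and \eqref{fin}, $\|u^{\rm rad}\|_{H^1}\leq\varepsilon$ if $t_0$ is small. This proves theorem \ref{T}. \qed

\begin{proof}[Proof of corollary \ref{C}]
Let $T_k$ be the maximum of $t^{-2}(1+\Phi(t))$ on $[2^{-k-2},1]$, and define $\tau(t)$ by
$$t=\vartheta(\tau)=\sum_{k\geq1}2^{-k}\frac{T_k}{T_k+\tau}.$$
The function $\vartheta$ decreases to zero, $\tau|\vartheta'|\leq1$, and $\tau|\vartheta''|\leq2|\vartheta'|$. Since $\omega=1/|\vartheta'|$, the scale $\lambda=e^{-\tau}$ is admissible. Moreover $\vartheta(T_k)\geq2^{-k-1}$, so
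$$\lambda(t)^{-1}\geq\tau(t)\geq t^{-2}(1+\Phi(t)),\quad0<t\leq1/4.$$
Theorem \ref{T} with $K=1$, $m=10^4$ and $\varepsilon=1$ gives $u$. Its image $v$ under \eqref{pc} is an $H^1$ solution on $[1/t_0,\infty)$ with the same mass, and for large $t$
$$\|\nabla v(t)\|_2\geq t^{-1}\|\nabla u(1/t)\|_2-\tfrac12\|xu(1/t)\|_2\geq\Phi(1/t).\qedhere$$
\end{proof}

\end{document}
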